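\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\vphi}{\varphi}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sd}{Sd}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CAR}{CAR}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\title[Maximal complexity of ITPFI factors and of states]{Maximal complexity of infinite tensor products of matrix algebras and of states on the injective type $\mathrm{III}_1$ factor}
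\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that isomorphism of infinite tensor products of matrix algebras (ITPFI factors) is a complete orbit equivalence relation. Classifying these factors is therefore exactly as hard as classifying all separable von Neumann algebras. The main ingredient is a construction, based on additive randomized encodings, of approximately transitive flows with very large non-abelian centralizers. We also show that the Hartglass--Nelson classification of extremal almost periodic states on the injective type $\mathrm{III}_1$ factor is sharp: if either hypothesis is removed, conjugacy of states with a prescribed point spectrum becomes a complete orbit equivalence relation.
\end{abstract}

\maketitle

\section*{Introduction}

Powers obtained the first uncountable family of non-isomorphic factors in \cite{Pow67} by forming infinite tensor products
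\begin{equation}\label{eqn:ITPFI}
    \bigotimes_{n\in\N}(M_{d_n}(\C),\omega_n)
\end{equation}
of matrix algebras with respect to faithful states. Such factors are called \emph{ITPFI}, and their classification was begun by Araki and Woods in \cite{AW68}. By the work of Connes, Krieger, and Haagerup, separable injective type $\mathrm{III}$ factors are determined by their flows of weights \cite{Con76,Kri76,Haa87}. In particular there is only one of type $\mathrm{III}_1$, denoted $R_\infty$. Connes and Woods showed in \cite{CW85} that the ITPFI factors among them are those whose flow is \emph{approximately transitive} (AT), a weak form of the rank one property.

When every tensor factor in (\ref{eqn:ITPFI}) is repeated infinitely often, even the product state can be classified. For a faithful normal state $\vphi$, let $\Sd(\vphi)$ be the point spectrum of its modular operator $\Delta_\vphi$. The state is \emph{almost periodic} if $\Delta_\vphi$ is diagonalizable, \emph{extremal} if its centralizer is a factor, and \emph{ergodic} if its centralizer is $\C$. For each countable subgroup $\Lambda\leq\R_+$, a tensor product of Powers states gives an injective factor with an extremal almost periodic state $(R_\Lambda,\vphi_\Lambda)$ such that $\Sd(\vphi_\Lambda)=\Lambda$. Extending Haagerup's theorem on periodic states \cite{Haa89}, Hartglass and Nelson proved in \cite{HN24} that a diffuse separable injective factor has no other extremal almost periodic states. On $R_\infty$, such states are thus classified by the countable dense subgroups of $\R_+$.

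In this article we determine how hard it is to classify general infinite tensor products, and general states on $R_\infty$. A \emph{Borel reduction} between equivalence relations on standard Borel spaces is a Borel map under which two points are equivalent if and only if their images are. An \emph{orbit equivalence relation} is one induced by a Borel action of a Polish group. We call a relation \emph{complete} if it reduces to an orbit equivalence relation and every orbit equivalence relation reduces to it. Our main result is the following.

\begin{thmalpha}\label{thm:A}
Isomorphism of ITPFI factors is complete. More precisely, for every Borel action of a Polish group $G$ on a standard Borel space $Y$, there is a Borel map sending $y\in Y$ to a sequence of faithful states $\omega_{y,n}$ on matrix algebras $M_{d_{y,n}}(\C)$ such that
\[
    \bigotimes_{n\in\N}(M_{d_{y,n}}(\C),\omega_{y,n})\cong\bigotimes_{n\in\N}(M_{d_{y',n}}(\C),\omega_{y',n})\qquad\Longleftrightarrow\qquad Gy=Gy'
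\]
as von Neumann algebras.
\end{thmalpha}

Isomorphism of separable von Neumann algebras and isomorphism of separable C*-algebras both reduce to orbit equivalence relations (see \cite{TL15} and \cite{EFP13}). So each such algebra can be assigned an ITPFI factor, in a Borel way, as a complete invariant. It also follows that isomorphism of ITPFI factors is complete analytic, hence not Borel. The strongest earlier results we know of are that this relation is not smooth, due to Woods \cite{Woo73}, and that it is not classifiable by countable structures, due to Sasyk and T\"ornquist \cite{ST10}. Theorem~\ref{thm:A} confirms, already within the ITPFI factors, the conjecture that isomorphism of factors is universal for actions of the unitary group (see \cite{TL15}).

The analogy with rank one would suggest the opposite conclusion. A probability measure preserving rank one transformation has simple spectrum, hence an abelian centralizer, and isomorphism of such transformations is Borel \cite{FRW11}. The construction behind Theorem~\ref{thm:A} shows that nonsingular AT systems behave very differently.

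\begin{thmalpha}\label{thm:B}
There is a nonsingular AT transformation that commutes with a faithful action of $\Aut([0,1],\mathrm{Leb})$, and whose Koopman operator has a non-zero summand of infinite multiplicity. There is an ITPFI factor whose flow of weights has $\Aut([0,1],\mathrm{Leb})$ in its centralizer.
\end{thmalpha}

Our last main result returns to states. We say conjugacy is complete on a class of states if the reductions can be chosen with values in that class.

\begin{thmalpha}\label{thm:C}
Let $\Lambda\leq\R_+$ be a countable subgroup. Conjugacy under $\Aut(R_\infty)$ is complete on each of the following classes of faithful normal states on $R_\infty$:
\begin{enumerate}[label=(\roman*)]
    \item the almost periodic states with point spectrum $\Lambda$, provided $\Lambda$ is dense;
    \item the extremal states with point spectrum $\Lambda$;
    \item the ergodic states.
\end{enumerate}
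In (ii) and (iii), the states used in the reduction can be taken to have unitarily equivalent modular operators.
\end{thmalpha}

For dense $\Lambda$, the classes (i) and (ii) intersect in a single conjugacy class by \cite{HN24}. The class (iii) is generic, by Marrakchi and Vaes \cite{MV23}. Theorem~\ref{thm:C} should also be compared with the recent positive results of Houdayer and Marrakchi. They showed that every separable almost periodic type $\mathrm{III}_1$ factor has an extremal almost periodic state \cite{HM26a}, and they classified up to \emph{cocycle} conjugacy the flows with full Connes spectrum on the hyperfinite $\mathrm{II}_1$ factor \cite{HM26b}.

The strategy is as follows. Section~\ref{sec:measures} encodes an arbitrary orbit equivalence relation by measure classes on a compact abelian group. It covers the acting group by a completion of a free group, an idea from Ding's work on surjectively universal groups (see \cite{Din12,DLP26}), but it uses a median graph in place of a Graev metric. Section~\ref{sec:pmp} turns measure classes into probability measure preserving actions. It uses weak limits of powers in the manner of Katok and Stepin, together with Roy's idea of recovering a system from the first chaos of its Poisson suspension \cite{Roy09}. For $\Z$-actions, these two preparatory sections give the statement conjectured by Sabok in \cite{BCF23}. We include full proofs since we know of no published source.

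The central step is in Section~\ref{sec:AT}, where we attach to \emph{every} measure preserving transformation an AT transformation that remembers its infinite Cartesian power. This requires simulating multiplication in a non-abelian finite group by convolution on $\Z$, up to a small error in total variation. Such simulations are known in cryptography as statistical additive randomized encodings. They were introduced in \cite{HIKR23}, and their existence is a theorem of Bitansky, Erabelli, Garg, and Ishai \cite{BEGI25}. To our knowledge they have not previously been used in ergodic theory or operator algebras. Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:AB}, and Theorem~\ref{thm:C} in Section~\ref{sec:C}.

We remark that two questions are not settled here. We do not bound the sizes $d_{y,n}$, so we do not determine the complexity of tensor products of $2\times 2$ matrices. Also, Theorem~\ref{thm:B} concerns nonsingular transformations, and it does not decide whether a \emph{probability measure preserving} AT transformation must have simple spectrum.

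\section{Preliminaries}

All von Neumann algebras have separable predual, and $\N=\{1,2,\ldots\}$. We refer to \cite{Tak03} for modular theory and to \cite{BK96,Kec95} for descriptive set theory. For a faithful normal state $\vphi$ on $M$, we write $\|x\|_\vphi=\vphi(x^*x)^{1/2}$ and
\[
    M^{(\vphi,\lambda)}:=\{x\in M\colon\sigma_t^\vphi(x)=\lambda^{it}x\ \forall t\in\R\},\qquad M^\vphi:=M^{(\vphi,1)}.
\]
A $\sigma^\vphi$-invariant subalgebra is the range of a $\vphi$-preserving conditional expectation. So it is injective when $M$ is, and its modular group is the restriction of $\sigma^\vphi$. If $M$ is a factor, then by \cite[Section 3.2]{Con73}
\begin{equation}\label{eqn:S}
    S(M)=\bigcap_e\Sp(\Delta_{\vphi|_{eMe}}),
\end{equation}
where $e$ runs over the non-zero central projections of $M^\vphi$. The set $S(M)\setminus\{0\}$ is a closed subgroup of $\R_+$, and it equals $\R_+$ exactly when $M$ is of type $\mathrm{III}_1$. For a finite dimensional subfactor $F\leq M$ we put $F^c:=F'\cap M$.

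Measures carry the total variation norm. A nonsingular transformation $S$ of $(O,\mu)$ is \emph{AT} if, for all probability measures $\nu_1,\ldots,\nu_r\ll\mu$ and $\epsilon>0$, there is a probability measure $\nu\ll\mu$ such that each $\nu_i$ is within $\epsilon$ of the convex hull of $\{S^k_*\nu\colon k\in\Z\}$. The definition for flows is analogous. We use three facts from \cite{CW85}: AT implies ergodicity; the flow under a constant function over an AT transformation is AT; and an injective type $\mathrm{III}_0$ factor is ITPFI if and only if its flow of weights is AT.

We call a family $(M_y,\vphi_y)_{y\in Y}$ of infinite dimensional von Neumann algebras with faithful normal states \emph{Borel} if each $M_y$ comes with a generating sequence of contractions $x_n(y)$ whose joint $*$-moments are Borel in $y$. The Gram--Schmidt process then identifies each $L^2(M_y,\vphi_y)$ with $\ell^2$, so that the cyclic vector is fixed and the maps $y\mapsto x_n(y)\in B(\ell^2)$ are Borel. Thus $y\mapsto M_y$ is a Borel map into the Effros Borel space. Since the algebras are in standard form, two of them are isomorphic if and only if they are conjugate under $\mathcal{U}(\ell^2)$. This gives the upper bound in Theorem~\ref{thm:A}. The relation in Theorem~\ref{thm:C} is itself an orbit equivalence relation, since $\Aut(R_\infty)$ is Polish and acts continuously on the predual.

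The next lemma converts Borel families into the parameters used in our theorems.

\begin{lem}\label{lem:Borel}
Let $(M_y,\vphi_y)_{y\in Y}$ be a Borel family.
\begin{enumerate}[label=(\roman*)]
    \item If $M_y\cong R_\infty$ for all $y$, then there is a Borel map $y\mapsto\psi_y\in(R_\infty)_*$ with $(R_\infty,\psi_y)\cong(M_y,\vphi_y)$.
    \item Suppose each $M_y$ is a type $\mathrm{III}$ ITPFI factor, and that a fixed subsequence of the generators consists of matrix units for commuting unital subfactors $P_{d,n}\cong M_d(\C)$, $d,n\in\N$. Then a presentation of $M_y$ in the form (\ref{eqn:ITPFI}) can be chosen as a Borel function of $y$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) All the $M_y$ lie in one $\mathcal{U}(\ell^2)$-orbit. An orbit map of a Borel action of a Polish group has a Borel right inverse, so there are Borel unitaries $u_y$ with $u_yM_yu_y^*=R_\infty$. Use them to transport $\vphi_y$.

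(ii) Fix $y$ and omit it from the notation. We choose commuting finite dimensional subfactors $F_1,F_2,\ldots$ such that, with $G_n:=F_1\vee\cdots\vee F_n$ and $G_0:=\C$:
\begin{enumerate}[label=(\alph*)]
    \item $x_1,\ldots,x_n$ are at $\|\cdot\|_\vphi$-distance less than $1/n$ from the unit ball of $G_n$;
    \item $\|\vphi|_{G_{n-1}^c}-\vphi|_{F_n}\otimes\vphi|_{G_n^c}\|<2^{-n}$.
\end{enumerate}
This is possible because $G_{n-1}^c\cong M$ is ITPFI. Indeed, a normal state on (\ref{eqn:ITPFI}) is a norm limit of states that differ from the product state only on finitely many tensor factors, so a long initial segment of a presentation of $G_{n-1}^c$ serves as $F_n$. By (b), the states $\vphi|_{F_1}\otimes\cdots\otimes\vphi|_{F_n}\otimes\vphi|_{G_n^c}$ converge in norm. The limit is normal, and it is a product state on $\bigcup_nG_n$, which is weakly dense by (a). Since $M$ is a factor, the GNS representation of the limit gives $M\cong\bigotimes_n(F_n,\vphi|_{F_n})$.

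It remains to make the choices Borel. Isomorphic finite dimensional subfactors of a factor are unitarily conjugate. So we may take $F_n=\Ad(v_1\cdots v_n)(P_{d_n,n})$ with $v_n$ a unitary in $(P_{d_1,1}\vee\cdots\vee P_{d_{n-1},n-1})^c$. Let $\mathcal{E}$ be the expectation onto this relative commutant given by Haar averaging. Conditions (a) and (b) are open in $v_n$, so we may take $v_n=\exp(i\mathcal{E}(h))$ with $h$ a self-adjoint $*$-polynomial over $\mathbb{Q}[i]$ in the generators. There are countably many pairs $(d_n,h)$, and for each of them the conditions are Borel in $y$. Take the first pair that works.
\end{proof}

\section{Measure classes on a compact group}\label{sec:measures}

Let $W$ be a countably infinite set and $K:=(\Z/2\Z)^W$. We often view elements of $K$ as subsets of $W$. Let $\mathcal{P}(K)$ be the standard Borel space of probability measures on $K$ with full support. We write $m\approx m'$ if some permutation of $W$ carries $m$ to a measure equivalent to $m'$, and $m\sim m'$ if some continuous automorphism of $K$ does so. The goal of this section is the following.

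\begin{prop}\label{prop:measures}
For every Borel action of a Polish group $G$ on a standard Borel space $Y$, there is a Borel map $y\mapsto m_y\in\mathcal{P}(K)$ such that
\[
    Gy=Gy'\quad\Longleftrightarrow\quad m_y\approx m_{y'}\quad\Longleftrightarrow\quad m_y\sim m_{y'}.
\]
\end{prop}

We need some standard facts about median graphs, which are the $1$-skeleta of CAT(0) cube complexes (see \cite{Sag95,Che00,BC08}).
\begin{enumerate}[label=(M\arabic*)]
    \item Being opposite in a $4$-cycle generates an equivalence relation on edges, whose classes are called \emph{walls}. Deleting a wall leaves two components, called \emph{half-spaces}. A geodesic uses one edge from each wall separating its endpoints, and no other edges.
    \item Every finite set of vertices lies in a finite convex subgraph.
    \item Place a median graph at each vertex of a tree. For each edge of the tree, choose an isomorphism between non-empty convex subgraphs of the two adjacent graphs, and join each point to its image by a new edge. The result is median, and the original graphs are convex in it. An increasing union of median graphs, each convex in the next, is median.
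\end{enumerate}

Let $\Gamma$ be the free group on $\bigsqcup_n\Sigma_n$, where $\Sigma_n=\{s_{n,j}\colon j\in\N\}$. Let $\Gamma_n$ be the subgroup generated by $\Sigma_1\cup\cdots\cup\Sigma_n$, with $\Gamma_0=\{1\}$. We construct left-invariant median graphs $\cX_n$ with vertex sets $\Gamma_n$, starting from a point. Given $\cX_{n-1}$, use (M2) to choose a finite convex set $Q_n\subset\Gamma_{n-1}$ containing all words of length at most $n$ in $\{s_{i,j}\colon i<n,\ j\leq n\}$. Let $\cX_n$ consist of the translates of $\cX_{n-1}$ together with the \emph{level $n$ edges}
\begin{equation}\label{eqn:edges}
    \{\gamma k,\gamma sk\}\qquad\gamma\in\Gamma_n,\ s\in\Sigma_n,\ k\in Q_n.
\end{equation}
The cosets $\gamma\Gamma_{n-1}$ form the vertices of a Bass--Serre tree, in which each pair $(\gamma,s)$ is an edge from $\gamma\Gamma_{n-1}$ to $\gamma s\Gamma_{n-1}$. Over this edge, (\ref{eqn:edges}) matches the convex sets $\gamma Q_n$ and $\gamma sQ_n$. So $\cX_n$ and $\cX:=\bigcup_n\cX_n$ are median by (M3).

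A $4$-cycle in $\cX_n$ either lies in a translate of $\cX_{n-1}$ or has the form $\gamma k,\gamma k',\gamma sk',\gamma sk$. By induction, opposite edges have the same level, so walls and half-spaces have well-defined levels. Let $\cH$ be the countable set of half-spaces of $\cX$, and define $f_\gamma\in[0,1]^{\cH}$ by
\[
    f_\gamma(h):=2^{-\mathrm{level}(h)}\,1_h(\gamma).
\]
Then $\Gamma$ permutes $\cH$, and $f_\gamma=\gamma f_1$. By (M1), $\|f_\gamma-f_{\gamma'}\|_2^2$ is twice the sum of $4^{-\mathrm{level}}$ over the edges of a geodesic from $\gamma$ to $\gamma'$.

The permutations $\theta$ of $\cH$ with $\theta f_1-f_1\in\ell^2(\cH)$ form a Polish group, because $\theta\mapsto(\theta f_1-f_1,\theta)$ identifies them with a closed subgroup of $\ell^2(\cH)\rtimes\Sym(\cH)$. Let $\overline{\Gamma}$ be the closure of $\Gamma$ in this group.

\begin{lem}\label{lem:cover}
Let $G$ be a Polish group with a compatible left-invariant metric $d\leq\frac14$. There is a continuous surjective homomorphism $p\colon\overline{\Gamma}\to G$ such that
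\begin{equation}\label{eqn:Lip}
    d(p(\gamma),p(\gamma'))\leq\|f_\gamma-f_{\gamma'}\|_2^2\qquad\gamma,\gamma'\in\Gamma.
\end{equation}
\end{lem}
\begin{proof}
Having defined $p$ on $\Gamma_{n-1}$, let it map $\Sigma_n$ onto a dense subset of the identity neighborhood
\[
    V_n:=\{g\in G\colon d(gp(k),p(k))\leq4^{-n}\ \forall k\in Q_n\}.
\]
Note that $V_1=G$. The endpoints of a level $n$ edge are sent to points at distance at most $4^{-n}$, and summing along a geodesic gives (\ref{eqn:Lip}). In particular $p$ is continuous on $\Gamma$. It extends to $\overline{\Gamma}$ because Polish groups are complete in their two-sided uniformity.

Every identity neighborhood in $\overline{\Gamma}$ contains $\Sigma_n$ for all large $n$. Indeed, $\|f_s-f_1\|_2^2=2\cdot4^{-n}$ for $s\in\Sigma_n$. Moreover, suppose a half-space $h$ contains exactly one endpoint of an edge $\{k,k'\}$. Once $k,k'\in Q_n$, the $4$-cycle $k,k',sk',sk$ shows that $sh=h$ for every $s\in\Sigma_n$.

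Consequently the image of each non-empty open set is somewhere dense, so preimages of closed nowhere dense sets are nowhere dense. By the Baire category theorem, the analytic subgroup $p(\overline{\Gamma})$ is non-meager, and so it is open by Pettis' theorem. It is also dense, hence equal to $G$.
\end{proof}

By \cite[Theorem 5.2.1]{BK96}, we may assume in Proposition~\ref{prop:measures} that $Y$ is Polish and the action is continuous. Fix a homeomorphic embedding $\iota\colon Y\to\prod_n[0,2^{-n}]\subset\ell^2(\N)$. Put $C:=\cH\sqcup\N$ and
\[
    v_y(g):=gf_1\oplus\iota(p(g)^{-1}y)\in[0,1]^C\qquad g\in\overline{\Gamma}.
\]
These vectors all lie in one coset of $\ell^2(C)$, and $v_y$ is continuous for the $\ell^2$-distance. Put $I:=\Gamma\times\N$, and let $a_y\in[0,1]^{I\times C}$ be the matrix whose row $(\gamma,j)$ is $v_y(\gamma)$.

\begin{lem}\label{lem:matrices}
One has $Gy=Gy'$ if and only if $(\rho\times\theta)a_y-a_{y'}\in\ell^2(I\times C)$ for some permutation $\rho$ of $I$ and some permutation $\theta$ of $C$ fixing $\N$ pointwise.
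\end{lem}
\begin{proof}
Suppose $Gy=Gy'$. By Lemma~\ref{lem:cover}, $y'=p(\theta)y$ for some $\theta\in\overline{\Gamma}$. Then $\theta v_y(g)=v_{y'}(\theta g)$, so $\theta v_y(\Gamma)$ and $v_{y'}(\Gamma)$ have the same closure. Each row is repeated infinitely often, so a back-and-forth argument matches the rows of the two matrices with error at most $2^{-k}$ at step $k$. This defines $\rho$.

Conversely, suppose $\rho$ and $\theta$ are given. The repetition of rows now implies that $\theta v_y(\Gamma)$ and $v_{y'}(\Gamma)$ have the same closure. Let $d_0$ be a complete compatible metric on $G$, and set $\gamma_1=1$. Given $\gamma_n$, use (\ref{eqn:Lip}) to choose $\epsilon_n\leq2^{-n}$, smaller than all earlier tolerances, such that
\[
    \|f_\gamma-f_{\gamma_n}\|_2<2\epsilon_n\quad\Longrightarrow\quad d_0(p(\gamma),p(\gamma_n))<2^{-n}.
\]
Choose $\gamma_n'$ with $\|\theta v_y(\gamma_n)-v_{y'}(\gamma_n')\|_2<\epsilon_n$. Next choose $\epsilon_n'\leq\epsilon_n$ with the analogous property at $\gamma_n'$, and then $\gamma_{n+1}$ with $\|\theta v_y(\gamma_{n+1})-v_{y'}(\gamma_n')\|_2<\epsilon_n'$. We obtain
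\[
    \|f_{\gamma_{n+1}}-f_{\gamma_n}\|_2<2\epsilon_n\qquad\text{and}\qquad\|f_{\gamma_{n+1}'}-f_{\gamma_n'}\|_2<2\epsilon_n'.
\]
Hence $p(\gamma_n)$ and $p(\gamma_n')$ converge, say to $g$ and $g'$. Comparing the $\N$-coordinates gives $\iota(g^{-1}y)=\iota(g'^{-1}y')$, so $Gy=Gy'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:measures}]
Identify $W$ with $I\times C$. Let $\mu_y$ be the product measure on $K$ under which coordinate $w$ equals $1$ with probability $(1+a_y(w))/3$. It is non-atomic with full support. By Kakutani's theorem \cite{Kak48}, two product measures with parameters in $[\frac13,\frac23]$ are equivalent exactly when the difference of their parameters is square summable.

Let $\cA\subset K$ consist of the sets of size one or two, the rows $\{i\}\times C$, the columns $I\times\{c\}$, and the sets $W_n:=I\times(C\setminus\{1,\ldots,n\})$ for $n\geq0$. Fix a purely atomic probability measure $\nu$ whose set of atoms is $\cA$, and put $m_y:=\frac12(\mu_y+\nu)$. The permutations $\rho\times\theta$ in Lemma~\ref{lem:matrices} preserve $\cA$, so $Gy=Gy'$ implies $m_y\approx m_{y'}$. This in turn implies $m_y\sim m_{y'}$.

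Now let $\pi\in\Aut(K)$ witness $m_y\sim m_{y'}$. Then $\pi(\cA)=\cA$, and $\pi_*\mu_y$ is equivalent to $\mu_{y'}$. The accumulation points of $\cA$ are the singletons, $\emptyset$, and $I\times\cH$, and of these only the singletons belong to $\cA$. So $\pi$ permutes the singletons. They generate a dense subgroup, so $\pi$ comes from a permutation of $W$.

The sets $W_n$ are the infinite members of $\cA$ that properly contain another infinite member. They form a strictly decreasing chain, so $\pi$ fixes each of them, and hence it fixes each column $I\times\{n\}$. The minimal infinite members are the rows and the columns, and among them the rows are those meeting $I\times\{1\}$ in exactly one point. Thus $\pi=\rho\times\theta$ with $\theta$ fixing $\N$ pointwise. Kakutani's theorem and Lemma~\ref{lem:matrices} give $Gy=Gy'$.
\end{proof}

\section{Gaussian and Poisson actions}\label{sec:pmp}

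In this section we convert measures on $K$ into probability measure preserving actions. The first lemma supplies weak limits that will also be needed in Section~\ref{sec:C}. Put $n_k:=(2k)!$ and $n_k':=(2k+1)!$.

\begin{lem}\label{lem:limits}
There are ergodic measure preserving transformations $S_0,S_1$ of $\sigma$-finite standard measure spaces whose Koopman operators satisfy, in the weak operator topology,
\[
    U_0^{n_k}\to\tfrac12,\qquad U_0^{n_k'}\to1,\qquad U_1^{n_k}\to1,\qquad U_1^{n_k'}\to0.
\]
\end{lem}
\begin{proof}
We use cutting and stacking. Given a column of height $k!$, cut it into $r_k\leq k$ subcolumns of equal width, stack them, and add $(k+1-r_k)k!$ spacers on top. If $r_k\geq2$ infinitely often, this defines an ergodic invertible transformation $S$. For unions $P,P'$ of levels of the $k$th column, the measure of $S^{k!}P\cap P'$ is $1-1/r_k$ times that of $P\cap P'$. For $S_0$, take $r_k=2$ for even $k$ and $r_k=k$ for odd $k$. For $S_1$, take $r_k=k$ for even $k$ and $r_k=1$ for odd $k$.
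\end{proof}

\begin{prop}\label{prop:pmp}
Let $\Lambda\leq\R_+$ be countable and let $\lambda_0\in\Lambda\setminus\{1\}$. There is a standard Borel $\Lambda$-space $X$ and a Borel map $m\mapsto\eta_m$ from $\mathcal{P}(K)$ to the non-atomic invariant probability measures on $X$ with the following properties, where $X_m:=(X,\eta_m)$ and $\Lambda$ acts diagonally on $X_m^\N$:
\begin{enumerate}[label=(\roman*)]
    \item $X_m^\N$ is ergodic, and it is mixing along every sequence drawn from distinct cosets of $\lambda_0^\Z$;
    \item if $m\approx m'$, then $X_m\cong X_{m'}$;
    \item if $X_m^\N\cong X_{m'}^\N$, then $m\sim m'$.
\end{enumerate}
\end{prop}
\begin{proof}
View $S_i$ as an action of $\lambda_0^\Z$ and induce it to an ergodic $\Lambda$-space $\Omega_i$. Since $\Lambda$ is abelian, $\lambda_0$ acts on $\Omega_i$ as a disjoint union of copies of $S_i$, so the limits in Lemma~\ref{lem:limits} persist. Let $Z$ be the product over $W$ of copies of the Gaussian $\Lambda$-space associated with $L^2_\R(\Omega_1)$. The group $K$ acts on $Z$ by changing the signs of the copies, and this action commutes with $\Lambda$.

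Let $F$ be the quotient of $K\times K$ that identifies $(\omega,\kappa)$ with $(\omega,\kappa+\omega)$. Give it the image of $m\otimes\mathrm{Haar}$, and let $K$ act by translating $\kappa$. Put
\[
    \Xi_m:=F\times\R\times\Omega_0,
\]
where $\R$ has Lebesgue measure, $K$ acts on $F$, and $\Lambda$ acts on $\Omega_0$. Let $\Pi(\Xi_m)$ be the space of the Poisson point process on $\Xi_m$, and define
\[
    X_m:=(Z\times\Pi(\Xi_m))/K.
\]
The underlying Borel $\Lambda$-space is standard, as $K$ is compact, and it does not depend on $m$. The measure is non-atomic and Borel in $m$.

We have $X_m^\N=(Z^\N\times\Pi(\N\times\Xi_m))/K^\N$, where $K^\N$ acts on $\{j\}\times\Xi_m$ through its $j$th coordinate. The Poisson chaos decomposition (see \cite{Roy09}) gives
\[
    L^2(X_m^\N)=\bigoplus_{n\geq0}\mathcal{L}_n,\qquad\mathcal{L}_n:=\left(L^2(Z^\N)\otimes L^2(\N\times\Xi_m)^{\odot n}\right)^{K^\N},
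\]
where $\odot$ denotes the symmetric tensor power. The Koopman operators of $\lambda_0^{n_k}$ converge weakly to $2^{-n}$ on $\mathcal{L}_n$. On $L^2(Z^\N)$, those of $\lambda_0^{n_k'}$ converge weakly to the projection onto the constants. This proves ergodicity. Along a sequence from distinct cosets, the Koopman operators on $L^2(\Omega_0)$ and $L^2(\Omega_1)$ tend weakly to zero, which gives the rest of (i).

For (ii), the construction is natural under permutations of $W$, so we may assume that $m$ and $m'$ are equivalent. Multiplying the $\R$-coordinate by $\frac{dm}{dm'}(\omega)$ is then a measure preserving isomorphism $\Xi_m\to\Xi_{m'}$ that commutes with $K$ and $\Lambda$.

For (iii), let $\Phi\colon L^2(X_m^\N)\to L^2(X_{m'}^\N)$ be induced by an isomorphism. Put $B:=Z^\N/K^\N$ and $E_m:=(Z^\N\times\N\times\Xi_m)/K^\N$, so that $\mathcal{L}_0=L^2(B)$ and $\mathcal{L}_1=L^2(E_m)$.

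\medskip
\noindent\textbf{Claim 1:} There is a $\Lambda$-equivariant $*$-isomorphism $\Psi\colon L^\infty(E_m)\to L^\infty(E_{m'})$ mapping $L^\infty(B)$ onto itself.
\medskip

The map $\Phi$ intertwines the weak limits along $\lambda_0^{n_k}$, so it respects the spaces $\mathcal{L}_n$. It therefore restricts to an automorphism of $L^\infty(B)$ and to an equivariant unitary $V\colon L^2(E_m)\to L^2(E_{m'})$. This unitary preserves real functions and satisfies $V(bf)=\Phi(b)Vf$ for $b\in L^\infty(B)$.

A real $f\in L^2(E_m)$ corresponds to the compensated Poisson integral of $f(z,\cdot)$. Conditionally on $z\in Z^\N$, this random variable has characteristic function
\[
    t\mapsto\exp\int_{\N\times\Xi_m}\left(e^{itf(z,\cdot)}-1-itf(z,\cdot)\right),
\]
which depends only on the image of $z$ in $B$. The L\'evy measure of this conditional law is the distribution of $f(z,\cdot)$ on $\R\setminus\{0\}$. Since $\Phi$ respects conditional laws over $B$, uniqueness of L\'evy measures and integration over $B$ show that $f$ and $Vf$ have the same distribution on $\R\setminus\{0\}$. So $V$ is a bijection between the indicator functions of sets of finite measure. It preserves inner products, hence inclusions of sets, and so it comes from an isomorphism of measure algebras. Then $\Psi:=\Ad(V)$ proves Claim 1.

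\medskip
Eliminating the coordinate $\kappa$ identifies $L^\infty(E_m)$ with the bounded functions of
\[
    (z,x,j,\omega,r)\in Z^\N\times\Omega_0\times\N\times(K,m)\times\R
\]
that are invariant, in the variable $z$, under $K_{j,\omega}:=\{\kappa\in K^\N\colon\kappa_j\in\{0,\omega\}\}$. For a family $u=(u_\lambda)_{\lambda\in\Lambda}$ of $\{\pm1\}$-valued functions in $L^\infty(B)$, consider the equations
\begin{equation}\label{eqn:eigen}
    \lambda\cdot f=u_\lambda f\qquad\lambda\in\Lambda.
\end{equation}
Let $q(u)$ be the join of the supports of their solutions in $L^\infty(E_m)$. Let $1_j$ be the indicator function of the $j$th copy, and put $q_{j,\chi}:=\frac12(1+\chi(\omega))1_j$ for $\chi\in\widehat{K}\setminus\{1\}$.

\medskip
\noindent\textbf{Claim 2:} The projections $q(u)$ other than $0$ and $1$ are exactly the $q_{j,\chi}$.
\medskip

We first check that $Z^\N\times\Omega_0$ is ergodic. Let $f$ be bounded and invariant, let $g\in L^2(Z^\N)$ have mean zero, and let $h\in L^1(\Omega_0)$. Translating $g\otimes h$ by $\lambda_0^{n_k'}$ does not change $\int f\,(g\otimes h)$. The translates of $g$ tend weakly to $0$, and those of $h$ tend to $h$ in $L^1$, so this integral vanishes. Thus $f$ is a function on $\Omega_0$, and hence constant.

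It follows that the solutions of (\ref{eqn:eigen}) in $L^\infty(Z^\N\times\Omega_0)$ are either all zero or the multiples of one unimodular function $e$. In the first case $q(u)=0$ by Fubini's theorem. In the second case $K^\N$ acts on $e$ by a character $\boldsymbol\chi=(\chi_j)_j$. Every character arises in this way: take for $e$ a finite product of signs of Gaussian variables, and put $u_\lambda:=(\lambda\cdot e)e$. The solutions in $L^\infty(E_m)$ are the functions $e(z,x)h(j,\omega,r)$ such that $h$ vanishes unless $\boldsymbol\chi$ is trivial on $K_{j,\omega}$. So $q(u)=1$ if $\boldsymbol\chi=1$, while $q(u)=q_{j,\chi_j}$ if $\chi_j$ is the only non-trivial component, and $q(u)=0$ otherwise. This proves Claim 2.

\medskip
By the two claims, $\Psi$ permutes the projections $q_{j,\chi}$. Since the measures have full support, $q_{j,\chi}q_{j',\chi'}\neq0$ exactly when $j=j'$. Also $\bigvee_\chi q_{j,\chi}=1_j$. Hence, for some $j$, the map $\Psi$ sends $\{\chi1_1\colon\chi\in\widehat{K}\}$ onto $\{\chi1_j\colon\chi\in\widehat{K}\}$. It thus restricts to an isomorphism $L^\infty(K,m)\to L^\infty(K,m')$ that induces an automorphism of $\widehat{K}$. By Pontryagin duality, $m\sim m'$.
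\end{proof}

\section{Approximately transitive skew products}\label{sec:AT}

We now show that a suitable cocycle of permutations makes every infinite Cartesian power approximately transitive. The first lemma is the two-party case of the main theorem of \cite{BEGI25}, transferred to $\Z$. We include a short proof, which secret-shares one of the two inputs and hides at least one share with high probability.

\begin{lem}\label{lem:ARE}
Let $F\colon A\times B\to C$ be a map of finite sets and let $\epsilon>0$. There are finitely supported probability measures $\alpha_a,\beta_b,\gamma_c$ on $\Z_{\geq0}$ and a map $D\colon\Z\to C$ such that $\gamma_c$ is carried by $D^{-1}(c)$ and
\[
    \|\alpha_a*\beta_b-\gamma_{F(a,b)}\|<\epsilon\qquad a\in A,\ b\in B.
\]
\end{lem}
\begin{proof}
We may assume $k:=|C|\geq2$, and we identify $C$ with $\Z/k\Z$. Let $V:=C^B$, with standard basis $(e_b)_{b\in B}$, and let $F_a\colon V\to C$ be the linear map with $F_a(e_b)=F(a,b)$. Fix $n\geq 2$ and put $J:=\{1,\ldots,n\}\times V\times(C\setminus\{0\})$. Define independent random subsets of $J$ as follows:
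\begin{itemize}
    \item $\mathbf{A}_a:=\{(i,v,o)\in J\colon o=F_a(v)+s_i\}$, where $s\in C^n$ is uniform subject to $\sum_is_i=0$;
    \item $\mathbf{B}_b:=\{(i,v,o)\in J\colon v=v_i\}$, where $(v_i)\in V^n$ is uniform subject to $\sum_iv_i=e_b$;
    \item $\mathbf{C}_c:=\{(i,v_i,o_i)\colon o_i\neq0\}$, where $(v_i)\in V^n$ is uniform, and $(o_i)\in C^n$ is independent of it and uniform subject to $\sum_io_i=c$.
\end{itemize}
We have $\mathbf{A}_a\cap\mathbf{B}_b=\{(i,v_i,o_i)\colon o_i\neq0\}$ with $o_i:=F_a(v_i)+s_i$. Here $(o_i)$ is independent of $(v_i)$ and uniform subject to $\sum_io_i=F(a,b)$. Condition on a value of $(o_i)$ with at least one zero entry. The vectors $v_i$ with $o_i\neq0$ are then independent and uniform, just as they are in $\mathbf{C}_{F(a,b)}$. So the laws of $\mathbf{A}_a\cap\mathbf{B}_b$ and $\mathbf{C}_{F(a,b)}$ differ by at most $2(1-1/k)^{n-1}$.

Choose distinct primes $(p_j)_{j\in J}$ with product $P$, and identify $\Z/P\Z$ with $\prod_{j\in J}\Z/p_j\Z$. Let $\bar\alpha_a$ be the law of an element chosen uniformly among those vanishing on $\mathbf{A}_a$, and define $\bar\beta_b$ likewise from $\mathbf{B}_b$. The sum of two such independent elements is uniform among those vanishing on $\mathbf{A}_a\cap\mathbf{B}_b$. Let $\bar\gamma_c$ be the law of an element chosen uniformly among those whose set of zero coordinates is exactly $\mathbf{C}_c$. On $\Z/P\Z$ we obtain
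\[
    \|\bar\alpha_a*\bar\beta_b-\bar\gamma_{F(a,b)}\|\leq2(1-1/k)^{n-1}+2\sum_{j\in J}1/p_j.
\]
Let $D(t)$ be the sum of the entries $o$ over all coordinates $(i,v,o)$ at which $t\bmod P$ vanishes. Then $D=c$ on the support of $\bar\gamma_c$.

Finally, regard these measures as living on $\{0,\ldots,P-1\}\subset\Z$, and let $\kappa$ be uniform on $\{0,P,\ldots,(L-1)P\}$. Put $\alpha_a:=\bar\alpha_a$, $\beta_b:=\bar\beta_b*\kappa$, and $\gamma_c:=\bar\gamma_c*\kappa$. A sum of two representatives exceeds its residue by $0$ or $P$, so this adds an error of at most $\|\delta_P*\kappa-\kappa\|=2/L$. Now take first $n$, then the primes, and then $L$ sufficiently large.
\end{proof}

Permutations act on densities by pushing forward the corresponding measures. We give $[M]:=\{1,\ldots,M\}$ the uniform measure.

\begin{lem}\label{lem:perm}
For $N,M\in\N$ and $\epsilon>0$, there are $N'>N$ and a probability density $f$ on $[M]^{N'}$ such that every probability density depending only on the first $N$ coordinates is within $\epsilon$, in $L^1$, of the convex hull of $\{\sigma f\colon\sigma\in\Sym(N')\}$.
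\end{lem}
\begin{proof}
Let $f$ be the normalized indicator of the event that the first $NM$ coordinates spell a fixed word containing each letter $N$ times. It suffices to approximate the normalized indicator $g$ of a word in the first $N$ coordinates. Move $N$ suitable letters of the fixed word to the first $N$ positions, and average over all placements of the other letters in the positions $N+1,\ldots,N'$. This gives $gh$, where $h$ is independent of $g$ and is an average of functions of mean $1$ bounded by $M^{NM}$. Two of these functions are independent unless their placements overlap, and the proportion of overlapping pairs tends to $0$ as $N'\to\infty$. Hence $\|gh-g\|_1\leq\|h-1\|_2\to0$.
\end{proof}

Let $\mathfrak{S}$ be the group of finitely supported permutations of $\N$, and let $\mathsf{t}$ be the generator of the first factor of $\Z\times\mathfrak{S}$. If $T$ is a measure preserving automorphism of $(X,\eta)$, then $\Z\times\mathfrak{S}$ acts on $(X^\N,\eta^\N)$, with $\mathsf{t}$ acting as $T^\N:=T\times T\times\cdots$. The following is the main result of this section. It is essential that the base and the cocycle do not depend on $T$.

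\begin{thm}\label{thm:AT}
There are a non-atomic nonsingular odometer $(O,\mu,S)$, a Borel map $c\colon O\to\Z\times\mathfrak{S}$, and integers $(q_n)_{n\in\N}$ with the following property. For every measure preserving automorphism $T$ of a non-atomic standard probability space $(X,\eta)$, the skew product
\[
    S_T(x,z):=(Sx,c(x)z)\qquad(x,z)\in O\times X^\N
\]
is AT, and $(S_T^{q_n})_*\nu\to(\id\times T^\N)_*\nu$ in norm for every finite measure $\nu\ll\mu\otimes\eta^\N$.
\end{thm}
\begin{proof}
We first choose the parameters. Set $N_0:=1$. Given $N_{n-1}$, put
\[
    e_n:=1+2+\cdots+n\qquad\text{and}\qquad M_n:=n^{e_n+2}N_{n-1}.
\]
Apply Lemma~\ref{lem:perm} to $N_{n-1}$, $M_n$, and $1/n$ to obtain $N_n$ and $f_n$. Then apply Lemma~\ref{lem:ARE} to the map $(\sigma,\tau)\mapsto\sigma\tau^{-1}$ on $\Sym(N_n)$, with error $1/n$, to obtain $\alpha^n_\sigma$, $\beta^n_\tau$, $\gamma^n_\rho$, and $D_n$. Choose $R_n$ so that all the measures $\alpha_\sigma^n*\beta_\tau^n$ and $\gamma_\rho^n$ are carried by $\{0,\ldots,R_n-1\}$. Let $\bar\gamma^n$ be the average of the $\gamma_\rho^n$, and let $\mu_n$ be a probability measure with support $\{0,\ldots,R_n-1\}$ such that $\|\mu_n-\bar\gamma^n\|<1/n$.

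Let $O$ be the space of digit sequences $x=(l_1,t_1,l_2,t_2,\ldots)$ with $0\leq l_n\leq n$ and $0\leq t_n<R_n$, and let $S$ be addition of $1$ with carries to the right. Let $\mu$ be the product measure under which $l_n$ is uniform and $t_n$ has law $\mu_n$. The place value of $l_n$ is $q_n:=\prod_{k<n}(k+1)R_k$, and that of $t_n$ is $q_n':=(n+1)q_n$. After discarding a countable set, the $S$-orbits are the tail equivalence classes. Define
\[
    u_n(x):=\mathsf{t}^{l_1+\cdots+l_n}D_1(t_1)\cdots D_{n-1}(t_{n-1}).
\]
For tail equivalent $x$ and $x'$, the sequence $u_n(x')u_n(x)^{-1}$ is eventually constant. Its limit $c(x',x)$ is a cocycle, and we put $c(x):=c(Sx,x)$.

Now fix $T$. On the set $\{l_n<n\}$, the map $S_T^{q_n}$ increases $l_n$ by one, leaves the other digits unchanged, and applies $T^\N$ to $z$. So if the density of a probability measure $\nu$ depends only on $z$ and on the digits before $l_n$, then
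\[
    \|(S_T^{q_n})_*\nu-(\id\times T^\N)_*\nu\|\leq\frac{2}{n+1}.
\]
The asserted convergence follows by approximation.

To prove that $S_T$ is AT, it suffices to treat finitely many probability densities $g$ that depend only on finitely many digits and on the $\mathcal{R}$-names of finitely many coordinates of $z$, for one finite partition $\mathcal{R}$ of $X$. Take $n\geq|\mathcal{R}|$ so large that only digits before $l_n$ and the first $N_{n-1}$ coordinates are involved. Write $x=(j,t,x^+)$, where $j\in\{0,\ldots,q_n'-1\}$ is the integer given by the digits before $t=t_n$, and $x^+$ consists of the later digits. Let $\mu^+$ be the law of $x^+$. Note that $u_n(x)$ depends only on $j$. We use two measure preserving changes of the fiber variable:
\[
    z=u_n(x)z'\qquad\text{and}\qquad z'=D_n(t)z''.
\]

In the variable $z'$, each $g$ depends only on $j$ and on the $\mathcal{R}'$-names of the first $N_{n-1}$ coordinates, where $\mathcal{R}':=\bigvee_{e=0}^{e_n}T^{-e}\mathcal{R}$ has at most $n^{e_n+1}$ atoms. As $X$ is non-atomic, it has a partition $\mathcal{Q}$ into $M_n$ sets of equal measure, all but at most $n^{e_n+1}$ of which lie in atoms of $\mathcal{R}'$. The probability that one of the first $N_{n-1}$ coordinates falls in an exceptional set is at most $1/n$. So conditioning $g$ on $j$ and on the $\mathcal{Q}$-names of these coordinates changes it by at most $2\|g\|_\infty/n$ in $L^1$.

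Use $\mathcal{Q}$ to view $f_n$ as a density on $X^\N$. By the choice of $f_n$ and $\mu_n$, the measure $g\cdot(\mu\otimes\eta^\N)$ is within $(2\|g\|_\infty+2)/n$ of the convex hull of the measures $\nu_{j,\sigma}$ given, in the variables $(j,t,x^+,z')$, by
\[
    \nu_{j,\sigma}:=\delta_j\otimes\bar\gamma^n\otimes\mu^+\otimes(\sigma f_n)\eta^\N\qquad\sigma\in\Sym(N_n).
\]
On the support of $\gamma^n_\rho$ we have $z''=\rho^{-1}z'$. Substituting $\tau=\rho^{-1}\sigma$, we find that in the variables $(j,t,x^+,z'')$
\begin{equation}\label{eqn:target}
    \nu_{j,\sigma}=\frac{1}{N_n!}\sum_{\tau\in\Sym(N_n)}\delta_j\otimes\gamma^n_{\sigma\tau^{-1}}\otimes\mu^+\otimes(\tau f_n)\eta^\N.
\end{equation}
In these same variables, define
\[
    \nu:=\frac{1}{N_n!}\sum_{\tau\in\Sym(N_n)}\delta_0\otimes\beta^n_\tau\otimes\mu^+\otimes(\tau f_n)\eta^\N.
\]
This measure is absolutely continuous because the law of each digit has full support.

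By the definition of the cocycle, moving along an $S_T$-orbit without changing $x^+$ does not change $z''$. So $S_T^{j+q_n's}$ sends $(0,t,x^+,z'')$ to $(j,t+s,x^+,z'')$ whenever $s\geq0$ and $t+s<R_n$. Therefore
\[
    \sum_s\alpha^n_\sigma(s)\,(S_T^{j+q_n's})_*\nu=\frac{1}{N_n!}\sum_{\tau\in\Sym(N_n)}\delta_j\otimes(\alpha_\sigma^n*\beta_\tau^n)\otimes\mu^+\otimes(\tau f_n)\eta^\N,
\]
and this is within $1/n$ of (\ref{eqn:target}). Thus each $g\cdot(\mu\otimes\eta^\N)$ is within $(2\|g\|_\infty+3)/n$ of the convex hull of the translates of the single measure $\nu$. Since $n$ can be arbitrarily large, $S_T$ is AT.
\end{proof}

\section{Proofs of Theorems~\ref{thm:A} and~\ref{thm:B}}\label{sec:AB}

Let $T$ and $S_T$ be as in Theorem~\ref{thm:AT}. Let $R_{0,1}$ be the injective type $\mathrm{II}_\infty$ factor, with trace $\mathrm{Tr}$ and a trace-scaling flow $(\vartheta_s)_{s\in\R}$. Define an automorphism $\zeta_T$ of $L^\infty(O\times X^\N)\bar\otimes R_{0,1}$ by
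\[
    \zeta_T(a)(S_T(x,z)):=\vartheta_{s(x)}(a(x,z)),
\]
where $s(x)$ is chosen so that $\zeta_T$ scales the trace $\mu\otimes\eta^\N\otimes\mathrm{Tr}$ by $e^{-1}$. The function $s$ involves only the Radon--Nikodym derivative of $S$, so it does not depend on $T$. Put
\[
    M(T):=\left(L^\infty(O\times X^\N)\bar\otimes R_{0,1}\right)\rtimes_{\zeta_T}\Z.
\]
Since $S_T$ is ergodic on a non-atomic space, this is the discrete decomposition of an injective type $\mathrm{III}_0$ factor. Its flow of weights is the flow under the constant function $1$ over $S_T$, or over $S_T^{-1}$ depending on a fixed sign convention (see \cite[Section XII.3]{Tak03}). By Theorem~\ref{thm:AT} and \cite{CW85}, $M(T)$ is ITPFI.

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $m_y$ be given by Proposition~\ref{prop:measures}. Apply Proposition~\ref{prop:pmp} with $\Lambda=\lambda_0^\Z$, let $T_y$ be the action of $\lambda_0$ on $X_{m_y}$, and put $M_y:=M(T_y)$.

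If $Gy=Gy'$, then there is an isomorphism $\phi$ from $T_y$ to $T_{y'}$. The map $\phi^\N$ intertwines the two actions of $\Z\times\mathfrak{S}$. So $\id\times\phi^\N$ conjugates $\zeta_{T_y}$ to $\zeta_{T_{y'}}$, and $M_y\cong M_{y'}$.

Conversely, suppose $M_y\cong M_{y'}$. Then the flows of weights are isomorphic. The ergodic components of their time-one maps are copies of the base transformations, so there is a nonsingular conjugacy from $S_{T_y}$ to $S_{T_{y'}}$. Passing to the limit along $(q_n)$, the same map conjugates $\id\times T_y^\N$ to $\id\times T_{y'}^\N$. By Proposition~\ref{prop:pmp}(i), the ergodic components of these two transformations are copies of $T_y^\N$ and $T_{y'}^\N$, which are therefore conjugate by a nonsingular map. By ergodicity, this map preserves the invariant probability measures. Proposition~\ref{prop:pmp}(iii) gives $m_y\sim m_{y'}$, and so $Gy=Gy'$.

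It remains to choose the presentations. Fix a faithful normal state $\vphi_0$ on $R_{0,1}$, and give $M_y$ the state obtained from $\mu\otimes\eta_{m_y}^\N\otimes\vphi_0$ and the canonical expectation. As generators take the implementing unitary, the indicators of a countable generating family of Borel subsets of $O\times X^\N$, and a generating sequence for $R_{0,1}$ that includes matrix units for commuting subfactors $P_{d,n}$. Their $*$-moments are integrals of fixed bounded Borel functions against $\mu\otimes\eta_{m_y}^\N$, so the family is Borel. Lemma~\ref{lem:Borel}(ii) completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take $X=[0,1]$ and $T=\id$. The diagonal action of $\Aut([0,1],\mathrm{Leb})$ on $X^\N$ is faithful and commutes with $\mathfrak{S}$. So it commutes with $S_T$, and it extends to a faithful action commuting with the flow of weights of $M(T)$. The mean zero functions of a single coordinate of $z$, with coefficients in $L^2(O)$, span a copy of
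\[
    L^2(O)\otimes\ell^2(\N)\otimes(L^2([0,1])\ominus\C).
\]
This subspace reduces the Koopman operator of $S_T$, which acts trivially on the last tensor factor.
\end{proof}

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

By Proposition~\ref{prop:measures} and Lemma~\ref{lem:Borel}(i), it suffices in each case to construct a Borel family $(M_m,\psi_m)_{m\in\mathcal{P}(K)}$, with $M_m\cong R_\infty$ and $\psi_m$ in the required class, such that
\begin{equation}\label{eqn:goal}
    m\approx m'\quad\Longrightarrow\quad(M_m,\psi_m)\cong(M_{m'},\psi_{m'})\quad\Longrightarrow\quad m\sim m'.
\end{equation}

\subsection*{Almost periodic states}
Let $\Lambda$ be dense, let $X_m$ be given by Proposition~\ref{prop:pmp}, and put $L_m:=L^\infty(X_m^\N)$. Let $\tau$ and $u_\lambda$ be the canonical trace and unitaries of $L_m\rtimes\Lambda$. Define $M_m\leq(L_m\rtimes\Lambda)\bar\otimes R_\Lambda$ as the weakly closed span of the elements
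\[
    fu_\lambda\otimes x\qquad f\in L_m,\ \lambda\in\Lambda,\ x\in R_\Lambda^{(\vphi_\Lambda,\lambda)},
\]
and let $\psi_m$ be the restriction of $\tau\otimes\vphi_\Lambda$. This is a Borel family. The algebra $M_m$ is invariant under the modular group, so it is injective. The displayed elements with a given $\lambda$ span a weakly dense subspace of $M_m^{(\psi_m,\lambda)}$. Hence $\psi_m$ is almost periodic with point spectrum $\Lambda$, and its centralizer $L_m\bar\otimes R_\Lambda^{\vphi_\Lambda}$ has center $L_m$.

For $f\in L_m$, the translate $\lambda\cdot f$ is the unique $f'\in L_m$ such that $af=f'a$ for all $a\in M_m^{(\psi_m,\lambda)}$. So $(M_m,\psi_m)$ determines the $\Lambda$-space $X_m^\N$, and (\ref{eqn:goal}) follows from Proposition~\ref{prop:pmp}. The same formula shows that the center of $M_m$ consists of $\Lambda$-invariant elements of $L_m$,  so $M_m$ is a factor.

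To determine its type, let $e\in L_m$ be a non-zero projection and let $J\subset\R_+$ be a non-empty relatively compact open interval. Then $J\cap\Lambda$ meets infinitely many cosets of $\lambda_0^\Z$. By Proposition~\ref{prop:pmp}(i), $e(\lambda\cdot e)\neq0$ for some $\lambda\in J\cap\Lambda$, and so $eM_m^{(\psi_m,\lambda)}e\neq0$. By (\ref{eqn:S}), $M_m$ is of type $\mathrm{III}_1$. This proves (i).

\subsection*{Extremal and ergodic states}
Let $(A,\vphi_A)$ be $(R_\Lambda,\vphi_\Lambda)$ in case (ii), and $\C$ in case (iii). We use quasi-free states (see \cite{AW64} or \cite[Chapter 17]{DG13}). For a bounded self-adjoint operator $h$ on a Hilbert space $\mathfrak{h}$, let $\CAR(\mathfrak{h},h)$ be the von Neumann algebra generated by the CAR algebra in the gauge-invariant quasi-free state with covariance $(1+e^h)^{-1}$. This algebra is injective, the state is faithful, and the $L^2$-space is the antisymmetric Fock space over $\mathfrak{h}\oplus\bar{\mathfrak{h}}$. A unitary $v$ intertwining two such operators induces a state-preserving isomorphism, implemented by the second quantization of $v\oplus\bar v$. The modular group corresponds to $v=e^{-ith}$.

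Write the unitaries in Lemma~\ref{lem:limits} as $U_j=e^{-ih_j}$, with $h_j$ bounded and self-adjoint on $\mathfrak{h}_j$. The weak limits $\frac12$ and $0$ show that $h_0$ and $h_1$ have no eigenvectors. Put
\[
    B_0:=\CAR(\ell^2(W)\otimes\mathfrak{h}_1,1\otimes h_1),\qquad B:=B_0\bar\otimes A,\qquad Q_m:=\CAR(L^2(K,m)\otimes\mathfrak{h}_0,1\otimes h_0),
\]
and let $\vphi$ be the product state on $B$. Sign changes on $\ell^2(W)$ give a faithful continuous $\vphi$-preserving action $\alpha$ of $K$ on $B$, which is trivial on $A$. Each of its spectral subspaces $B_\chi$, $\chi\in\widehat{K}$, is non-zero. Multiplication by characters on $L^2(K,m)$ gives a state-preserving action $\beta$ of $\widehat{K}$ on $Q_m$.

Let $\delta\colon B\to B\bar\otimes L(\widehat{K})$ be the coaction dual to $\alpha$, so that $\delta(b)=b\otimes u_\chi$ for $b\in B_\chi$. Define
\[
    M_m:=\delta(B)\vee(1\otimes Q_m)\leq B\bar\otimes(Q_m\rtimes_\beta\widehat{K}),
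\]
and let $\psi_m$ be the restriction of the natural product state. Again $M_m$ is invariant under the modular group, hence injective. As generators we use homogeneous elements of $B$ and the creation operators of the vectors $\chi\otimes\xi$, with $\xi$ in a fixed orthonormal basis of $\mathfrak{h}_0$. Their $*$-moments are polynomials in the Fourier coefficients of $m$, so the family is Borel. The construction is natural under permutations of $W$, and it depends on $m$ only through the unitary equivalence class of the representation of $\widehat{K}$ on $L^2(K,m)$. This gives the first implication in (\ref{eqn:goal}).

For $b\in B_\chi$ and $q\in Q_m$ we have $\delta(b)q=\beta_\chi(q)\delta(b)$. It follows that $b\otimes q\mapsto q\delta(b)$ extends to a unitary identification
\begin{equation}\label{eqn:L2}
    L^2(M_m)=L^2(B)\otimes L^2(Q_m),
\end{equation}
under which $\Delta_{\psi_m}$ is the tensor product of the two modular operators. Its unitary equivalence class does not depend on $m$. The eigenvectors of $\Delta_{\psi_m}$ span $L^2(A)$, so $\Sd(\psi_m)=\Sd(\vphi_A)$ and the centralizer of $\psi_m$ is the factor $A^{\vphi_A}$. Thus $M_m$ is a factor, and $S(M_m)=\Sp(\Delta_{\psi_m})$ by (\ref{eqn:S}). This spectrum is uncountable, so $M_m\cong R_\infty$.

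It remains to prove the second implication in (\ref{eqn:goal}). Let
\[
    \mathcal{K}_m:=L^2(B)\otimes L^2(K,m)\otimes(\mathfrak{h}_0\oplus\bar{\mathfrak{h}}_0)
\]
be the part of (\ref{eqn:L2}) with exactly one particle in $L^2(Q_m)$. It is a $\delta(B)$-sub-bimodule. The right action is the standard one on $L^2(B)$. The left action of $b\in B_\chi$ is $b\otimes\chi\otimes1$, so the left action of a general $b\in B$ is the decomposable operator $\omega\mapsto\alpha_\omega(b)$.

\medskip
\noindent\textbf{Claim:} The left and right actions on $\mathcal{K}_m$ together generate $B(L^2(B))\bar\otimes L^\infty(K,m)\otimes1$.
\medskip

The relative commutant $(B_0^K)'\cap B_0$ is invariant under both $\alpha$ and the modular group. Its $K$-fixed points form the center of $B_0^K$, which is fixed by the modular group and is therefore trivial. So its spectral subspaces for $K$ have dimension at most one. They are modular invariant, so they consist of eigenoperators, and the only eigenoperators in $B_0$ are scalars. Since $A$ is a factor, we get $(B^K)'\cap B=\C$. Hence the left action of $B^K$ and the right action of $B$ generate $B(L^2(B))\otimes1\otimes1$. Adding the left action of a non-zero element of $B_\chi$ yields $1\otimes\chi\otimes1$. This proves the claim.

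\medskip
Now let $\Phi\colon(M_m,\psi_m)\to(M_{m'},\psi_{m'})$ be an isomorphism. Pass to a subsequence of $(n_k)$ along which $\lambda^{in_k}$ converges for every $\lambda\in\Sd(\vphi_A)$. By Lemma~\ref{lem:limits}, $\Delta_{\psi_m}^{in_k}$ converges weakly to an operator whose absolute value is $2^{-n}$ on the part of (\ref{eqn:L2}) with $n$ particles in $L^2(Q_m)$. The same holds for $m'$, so the unitary induced by $\Phi$ preserves this particle number. The case $n=0$ shows that $\Phi\circ\delta=\delta\circ\Theta$ for some $\vphi$-preserving $\Theta\in\Aut(B)$. The case $n=1$ gives a unitary $\mathcal{K}_m\to\mathcal{K}_{m'}$ that intertwines the left and right actions of $b$ with those of $\Theta(b)$.

By the claim, this unitary induces an isomorphism
\[
    B(L^2(B))\bar\otimes L^\infty(K,m)\cong B(L^2(B))\bar\otimes L^\infty(K,m').
\]
Such an isomorphism is given by a nonsingular isomorphism $\theta\colon(K,m)\to(K,m')$ and a measurable field of unitaries on $L^2(B)$. Compatibility with the right actions forces these unitaries to have the form $w_\omega U_\Theta$, where $w_\omega\in B$ and $U_\Theta$ is the canonical implementation of $\Theta$. Compatibility with the left actions then gives
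\[
    \alpha_{\theta(\omega)}\circ\Theta=\Ad(w_\omega)\circ\Theta\circ\alpha_\omega
\]
for $m$-almost every $\omega$.

In particular $\Ad(w_\omega)$ preserves $\vphi$, so $w_\omega\in B^\vphi\subset A$. Since $A$ is generated by the eigenoperators of $\vphi$, we have $\Theta(A)=A$. As $\alpha$ is trivial on $A$, the last equation shows that $w_\omega$ commutes with $A$, and so it is a scalar. Thus $\Theta\alpha_\omega\Theta^{-1}=\alpha_{\theta(\omega)}$ almost everywhere. Because $m$ and $m'$ have full support, $\Theta$ normalizes the compact group $\alpha(K)\cong K$. The resulting continuous automorphism of $K$ agrees almost everywhere with $\theta$, so $m\sim m'$. This proves (ii) and (iii).\hfill$\square$

\end{document}
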